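\documentclass[11pt, a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath, amsthm, amssymb, mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{example}{Example}[section]

\newcommand{\xx}{\mathscr{X}}
\newcommand{\cn}{\mathcal{N}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\ka}{\mathfrak{a}}
\newcommand{\kb}{\mathfrak{b}}
\newcommand{\kg}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\kn}{\mathfrak{n}}
\newcommand{\kt}{\mathfrak{t}}
\newcommand{\ku}{\mathfrak{u}}
\newcommand{\bc}{\mathbf{C}}
\newcommand{\bq}{\mathbf{Q}}
\newcommand{\bz}{\mathbf{Z}}
\newcommand{\bp}{\mathbf{P}}
\newcommand{\bs}{\mathbf{S}}
\newcommand{\sbar}{\overline{\mathbf{S}}}
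\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\sym}{\mathrm{Sym}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\codim}{codim}

\title{On the Springer fibers of Kac--Moody groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a complex symmetrizable Kac--Moody group of indefinite type, and let $x$ lie in the pro-nilpotent radical of a Borel subalgebra. We prove that the Springer fiber $\xx_x$ is finite dimensional if and only if the adjoint orbit of $x$ does not accumulate at $0$, and that it is then equidimensional. We next classify the Steinberg cells of the Weyl group, which take the place of the nilpotent orbits. There are finitely many, and each is determined by the dimension of its generic Springer fiber. Finally, we show that the theorem of Kazhdan and Lusztig on fundamental domains of affine Springer fibers fails in every indefinite type.
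\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an indecomposable symmetrizable generalised Cartan matrix of size $r$. Let $\kg$ be the associated Kac--Moody algebra over $\bc$, completed in the direction of the positive roots. For $m\in\bz$, let $\kg(m)$ be the product of the weight spaces of height at least $m$. These subspaces form a basis of neighbourhoods of $0$ in $\kg$. Put $\kb=\kg(0)$ and $\kn=\kg(1)$.

Let $G$ be the Kac--Moody group of \cite{kumar}, with Borel subgroup $B$ and Weyl group $W$. The flag variety $\xx=G/B$ is an increasing union of projective varieties. For $x$ in $\cn=\Ad(G)\kn$, the \emph{Springer fiber} at $x$ is the closed ind-subvariety
$$
\xx_x=\{gB\in\xx\mid \Ad(g^{-1})x\in\kn\}.
$$

When $A$ is of finite type, these are the usual Springer fibers, and Spaltenstein \cite{spa} proved that they are equidimensional. When $A$ is of untwisted affine type, they are the affine Springer fibers of Kazhdan and Lusztig \cite{kl}, whose theory starts from three results. The fiber is finite dimensional exactly when $x$ is regular semisimple in the loop algebra. It is then equidimensional. And it has a fundamental domain of finite type for the action of a lattice. The dimension was computed by Bezrukavnikov \cite{b}.

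Steinberg \cite{st} showed how to recover the nilpotent orbits from the Weyl group. For $w\in W$, put
$$
\kn_w=\kn\cap\Ad(\dot w)\kn,\qquad V_w=\overline{\Ad(B)\kn_w},\qquad d(w)=\codim_{\kn}V_w .
$$
The $V_w$ are called the \emph{orbital varieties}. Say that $w$ and $w'$ are in the same \emph{Steinberg cell} if a dense open subset of $\kn_w$ lies in $\Ad(G)\kn_{w'}$, and the same holds with $w$ and $w'$ exchanged. In finite type, the cells correspond to the nilpotent orbits. Their affine counterparts are Lusztig's $S$-cells, which Finkelberg, Kazhdan and Varshavsky \cite{fkv} have related to the minimal root valuation strata. These are indexed by conjugacy classes of the finite Weyl group.

The definitions make sense for every $A$, so one can pose the following problem.

\begin{problem}\label{problem}
Suppose that $A$ is of indefinite type. Which Springer fibers are finite dimensional? Are they equidimensional, and do they have a fundamental domain of finite type? What are the Steinberg cells?
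\end{problem}

The affine theory relies on the characteristic polynomial of $x$ and on the torus which centralises it. Neither is available in indefinite type. He and Schremmer \cite{hs} have recently studied orbital integrals for Kac--Moody groups over finite fields, but we know of no earlier work on the geometry of these fibers. This paper answers the questions of problem \ref{problem}. We begin with what holds in every type.

\begin{thm}\label{main1}
\begin{enumerate}
\item Every Springer fiber is connected. If it is finite dimensional, it is equidimensional.
\item For a very general $x\in\kn_w$, we have $\dim\xx_x=d(w)$.
\item We have $d(w)\leq 4^r$ for all $w\in W$.
\end{enumerate}
\end{thm}

The bound in (3) is a geometric analogue of the boundedness of Lusztig's $a$-function, proved by Chen and Hu \cite{ch}. For the $a$-function, Lusztig \cite{lhecke}, 13.4, proposed as a bound the largest length of an element of a finite standard parabolic subgroup. The function $d$ can exceed that number, see example \ref{star}.

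The other results are particular to indefinite type. Here is the criterion for finite dimensionality.

\begin{thm}\label{main2}
Suppose that $A$ is of indefinite type, and let $x\in\cn$.
\begin{enumerate}
\item Let $\ka\subset\kn$ be a $B$-stable subspace containing some $\kg(m)$. If $\dim\xx_x\geq\dim(\kn/\ka)$, then $x$ is conjugate to an element of $\ka$.
\item The fiber $\xx_x$ is infinite dimensional if and only if $0$ lies in the closure of $\Ad(G)x$. In that case it contains a translate of every Schubert variety.
\end{enumerate}
\end{thm}

This is false in affine type. If $t$ is the loop variable and $h\neq0$ is a singular semisimple element, the fiber of $th$ is infinite dimensional, while the characteristic polynomial keeps the orbit away from $0$.

The Steinberg cells turn out to be classified by a single integer.

\begin{thm}\label{main3}
Suppose that $A$ is of indefinite type.
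\begin{enumerate}
\item For every $w\in W$, we have $\Ad(G)V_w=\{x\in\cn\mid\dim\xx_x\geq d(w)\}$.
\item The image of the map $z\mapsto(V_z,V_{z^{-1}})$ is the set of all pairs of orbital varieties of equal codimension.
\item The Steinberg cells are the level sets of $d$. In particular, there are at most $4^r+1$ of them.
\end{enumerate}
\end{thm}

Let $J$ be a set of simple reflections generating a finite group, with longest element $w_J$. Then $\ku_J=\kn_{w_J}$ is the pro-nilpotent radical of the parabolic subalgebra of type $J$. It is stable under $B$ and has codimension $\ell(w_J)$ in $\kn$. So the theorem contains a conjugacy statement in which no Springer fiber appears.

\begin{cor}
In indefinite type, $\Ad(G)\ku_J\subset\Ad(G)\ku_K$ if and only if $\ell(w_J)\geq\ell(w_K)$.
\end{cor}

The question on fundamental domains has a negative answer.

\begin{thm}\label{main4}
For every $A$ of indefinite type, there is a finite dimensional Springer fiber which cannot be written as $\Gamma\cdot F$, with $\Gamma$ a subgroup of $G$ and $F$ a subvariety of finite type.
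\end{thm}

The proof of theorems \ref{main2} and \ref{main3} goes as follows. To a closed $B$-stable subset $V\subset\kn$ of codimension $k$ is attached a polynomial $p_V$ in the roots, as in Joseph \cite{j}. If $p_V$ has nonzero degree on some $k$-dimensional subvariety of $\xx_x$, then $x$ is conjugate into $V$. The polynomials which have degree zero on all such subvarieties form a $W$-module, by the argument of Hotta \cite{h}. In indefinite type, $W$ is Zariski dense in an orthogonal group, and this forces the module to consist of the multiples of the invariant quadratic form. It remains to see that $p_V$ is not such a multiple. For orbital varieties we prove that $p_V$ is harmonic, by adapting an argument of Rossmann \cite{r}.

Degrees of components have also been used in the affine case, by Yun \cite{y} in the study of reduction types and by Lusztig \cite{l2}, 2.10, for fibers of dimension two. For the standard geometric representation of a Coxeter group, the density theorem is due to Benoist and de la Harpe \cite{bh}. We prove the version that we need.

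We do not determine the set of values of $d$, and we do not treat non-symmetrizable matrices.

\subsection*{Notations}

Our references are \cite{kac} for $\kg$ and \cite{kumar}, chapters VI--VIII, for $G$ and $\xx$. Let $T\subset B$ be the maximal torus and $\kt$ its Lie algebra. Let $\alpha_1,\dots,\alpha_r$ be the simple roots, $s_i$ the simple reflections and $Q=\bigoplus\bz\alpha_i$ the root lattice. We fix a rational $W$-invariant symmetric form $(\,,)$ on $Q$ with $(\alpha_i,\alpha_i)>0$. For a real root $\alpha$, let $e_\alpha$ be a basis vector of $\kg_\alpha$.

For $w\in W$, let $\Phi_w=\{\alpha>0\mid w^{-1}\alpha<0\}$. It consists of $\ell(w)$ real roots, and
$$
\kn=\kn_w\oplus\bigoplus_{\alpha\in\Phi_w}\kg_\alpha .
$$
Let $C_w=BwB/B$, let $X_w$ be its closure, and let $\xx^{\leq n}$ be the union of the $C_w$ with $\ell(w)\leq n$. A subvariety of $\xx$ is always contained in some $\xx^{\leq n}$, and $\dim\xx_x$ is the supremum of the dimensions of the subvarieties of $\xx_x$. The points $gB$ and $g'B$ are at distance $\ell(w)$ if $g^{-1}g'\in BwB$. This defines a $G$-invariant metric on $\xx$.

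Let $P_i$ be the minimal parabolic subgroup of type $i$, and put $\ku_i=\kn_{s_i}$. The projection $\pi_i:\xx\to G/P_i$ is a $\bp^1$-bundle, and we call its fibers the \emph{$i$-lines}. For $\lambda\in Q$, the line bundle $\cl_\lambda=G\times^B\bc_\lambda$ has degree $-\langle\lambda,\alpha_i^\vee\rangle$ on the $i$-lines. It is ample on all Schubert varieties when these $r$ degrees are positive. For a $B$-stable subset $V\subset\kn$ and $b=gB$, we write ${}^bV=\Ad(g)V$.

A subset of $\kn$ is called closed, open or constructible if it is the inverse image of such a subset, for the Zariski topology, of some $\kn/\kg(M)$. Codimension and irreducibility are read in that quotient. A \emph{very general} point of an irreducible closed subset is a point outside a countable union of proper closed subsets. Such points exist, by Baire's theorem for the product of the classical topologies.

\section{The generic Springer fibers}

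In this section, $A$ is of arbitrary type.

\subsection{Truncation}\label{truncation}

Fix $n\geq0$ and $m\geq1$. For $M$ large enough, we have
\begin{equation}\label{sandwich}
\kg(M)\subset{}^b\kg(m)\subset\kg(-M),\qquad\forall\, b\in\xx^{\leq n}.
\end{equation}
This is clear at the finitely many $T$-fixed points, and the outer terms are $B$-stable. Sending $b$ to ${}^b\kg(m)/\kg(M)$ gives a map from each $X_w\subset\xx^{\leq n}$ to a Grassmannian. It is a morphism, because it is one on a Bott--Samelson resolution and $X_w$ is normal. Therefore
$$
S^{\leq n}=\{(b,x)\in\xx^{\leq n}\times\kn\mid x\in{}^b\kn\}
$$
is the inverse image of a closed subvariety of $\xx^{\leq n}\times\kn/\kg(M)$. Moreover, the class of $x$ in ${}^b\kn/{}^b\kg(m)$ defines a regular section of the vector bundle $\ce_m=G\times^B(\kn/\kg(m))$ on every irreducible subvariety of it. When we speak of dimensions or cycles on $\kn$ or $S^{\leq n}$, we work modulo $\kg(M)$ for a large $M$.

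In the same way, the class of $x$ in ${}^b\kn/{}^b\ku_i$ defines a $T$-invariant section $\sigma_i$ of $\cl_{\alpha_i}$. For two distinct points $b,b'$ of an $i$-line, we have ${}^b\kn\cap{}^{b'}\kn={}^b\ku_i$. So for $b\in\xx_x$ there are two cases. If $\sigma_i(b,x)=0$, the $i$-line through $b$ is contained in $\xx_x$. Otherwise it meets $\xx_x$ only at $b$.

\subsection{Equidimensionality}

The argument of Spaltenstein and of Kazhdan and Lusztig \cite{kl}, \S4, carries over.

\begin{prop}\label{equidim}
Any two points of $\xx_x$ are joined by a chain of lines contained in $\xx_x$. If $\dim\xx_x=k<\infty$, every irreducible subvariety of $\xx_x$ is contained in one of dimension $k$.
\end{prop}

\begin{proof}
After a translation, the two points are $B$ and $wB$, so that $x\in\kn_w$. If $y$ is an initial segment of a reduced word for $w$, then $\Phi_y\subset\Phi_w$, and so $yB\in\xx_x$. Two consecutive such points lie on a line, which is then contained in $\xx_x$.

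Suppose that $\dim\xx_x=k$. Let $Z\subset\xx_x$ be closed and irreducible of dimension $k$, and let $L\subset\xx_x$ be an $i$-line through a point $b\in Z$. Let $D$ be an irreducible component through $b$ of the zero locus of $\sigma_i$ on $Z$. Then $\dim D\geq k-1$, and $Z'=\pi_i^{-1}\pi_i(D)$ is a closed irreducible subvariety of $\xx_x$ containing $L$. If $Z'=D$, then $L\subset Z$. If not, $\dim Z'=k$. In both cases $L$ lies in a closed irreducible subvariety of dimension $k$.

By the first assertion, these subvarieties cover $\xx_x$. Each is a component of some $\xx_x\cap\xx^{\leq n}$, so there are countably many. Since $\bc$ is uncountable, any irreducible subvariety of $\xx_x$ lies in one of them.
\end{proof}

We call these $k$-dimensional subvarieties the \emph{components} of $\xx_x$.

\subsection{Orbital varieties}

Let $S_w^\circ=\{(b,x)\in C_w\times\kn\mid x\in{}^b\kn\}$, and let $S_w$ be its closure in $X_w\times\kn$. The set $S_w^\circ$ is a vector subbundle of corank $\ell(w)=\dim C_w$ of $C_w\times\kn$. So $S_w$ is irreducible, and
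\begin{equation}\label{dimS}
\dim S_w=\dim\kn .
\end{equation}
The projection $\pr:S_w\to\kn$ is proper, with image $V_w$. For $n,k\geq0$, put
$$
\Sigma_{n,k}=\{x\in\kn\mid\dim(\xx_x\cap\xx^{\leq n})\geq k\}.
$$

\begin{prop}\label{semismall}
\begin{enumerate}
\item The set $\Sigma_{n,k}$ is closed, $B$-stable and of codimension at least $k$. Hence $\dim\xx_x\leq\codim V$ for a very general point $x$ of an irreducible closed subset $V\subset\kn$.
\item For every $x\in V_w$, the set $\{b\in\xx_x\mid x\in{}^bV_{w^{-1}}\}$ is nonempty of dimension at least $d(w)$.
\item For a very general $x\in\kn_w$, we have $\dim\xx_x=d(w)$.
\item We have $d(w^{-1})=d(w)$.
\end{enumerate}
\end{prop}

\begin{proof}
The map $S^{\leq n}\to\kn$ is proper and $B$-equivariant. By (\ref{dimS}), its source and target have the same dimension. This gives (1).

The condition $x\in{}^bV_{w^{-1}}$ is closed and $B$-invariant on $S_w$. It holds when $b=wB$, because $\kn_w=\Ad(\dot w)\kn_{w^{-1}}$. So it holds on all of $S_w$. By (\ref{dimS}), every fiber of the surjection $S_w\to V_w$ has dimension at least $d(w)$. This gives (2).

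By (1), the set $\Sigma_{n,d(w)+1}$ does not contain $V_w$. Being closed and $B$-stable, it does not contain $\kn_w$ either. Together with (2), this gives (3).

Finally, (2) shows that $\Ad(G)V_w=\Ad(G)V_{w^{-1}}$. By (2) and (3), the minimum of $\dim\xx_x$ on this set equals both $d(w)$ and $d(w^{-1})$.
\end{proof}

\subsection{A uniform bound}

Let $\ka\subset\kn$ be a subspace containing some $\kg(M)$, and let $x\in\ka$. The differential of the action map $B\times\ka\to\kn$ at $(1,x)$ has image $[\kb,x]+\ka$. Therefore
\begin{equation}\label{tangent}
\codim\overline{\Ad(B)\ka}\leq\codim\big([\kb,x]+\ka\big).
\end{equation}
We construct a suitable $x$ by sorting the roots into congruence classes. This is a variant of the known device of splitting the walls of a Coxeter group into finitely many families of disjoint walls, see \cite{dj}.

\begin{lem}\label{congruence}
Let $m$ be a positive multiple of $4$, and let $w\in W$. There exists $x\in\kg(m)\cap\kn_w$ such that $[\kb,x]+\kn_w$ has codimension at most $m^r$ in $\kn$.
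\end{lem}

\begin{proof}
A real root is conjugate to a simple root, so it does not lie in $2Q$. Let $\alpha\neq\beta$ be elements of $\Phi_w$ which are congruent modulo $mQ$. Then $a=\langle\beta,\alpha^\vee\rangle$ is congruent to $2$ modulo $4$, so $a\neq0$. If $a$ were negative, $\alpha+\beta$ would be a root. It would lie in $\Phi_w$ and in $2Q$, which is impossible. So $a>0$, and the representation theory of the $\mathfrak{sl}_2$ attached to $\alpha$ gives
\begin{equation}\label{onto}
[e_\alpha,\kg_{\beta-\alpha}]=\kg_\beta .
\end{equation}
In particular $\gamma=\beta-\alpha$ is a root. It lies in $mQ$, so it is imaginary and its height is a nonzero multiple of $m$. If $\gamma>0$, we get $\kg_\gamma\subset\kg(m)\cap\kn_w$.

Divide $\Phi_w$ into congruence classes modulo $mQ$. There are at most $m^r$ of them. List the elements of each class as $\beta_1,\dots,\beta_l$, by strictly increasing height. Let $\gamma$ run through the differences $\beta_{j+1}-\beta_j$ of all the classes, and put $x=\sum_\gamma x_\gamma$ with $x_\gamma\in\kg_\gamma$. By (\ref{onto}), choosing each $x_\gamma$ outside finitely many hyperplanes ensures that $[e_{\beta_j},x_{\beta_{j+1}-\beta_j}]\neq0$ for every class and every $j<l$.

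Modulo $\kn_w$, the vector $[e_{\beta_j},x]$ is then a combination of $e_{\beta_{j+1}},\dots,e_{\beta_l}$ whose first coefficient is nonzero. So $[\kb,x]+\kn_w$ contains $e_{\beta_2},\dots,e_{\beta_l}$, and its codimension is at most the number of classes.
\end{proof}

\begin{proof}[Proof of theorem \ref{main1}]
The first two assertions are propositions \ref{equidim} and \ref{semismall}(3). The third follows from (\ref{tangent}) and lemma \ref{congruence} with $m=4$.
\end{proof}

\section{Harmonic polynomials}

In the rest of the paper, $A$ is of indefinite type. By \cite{kac}, theorem 4.3, there is an element $\eta\in Q$ with positive coefficients such that
\begin{equation}\label{eta}
(\eta,\alpha_i)<0,\qquad i=1,\dots,r .
\end{equation}
Thus $(\eta,\eta)<0$, and $\cl_\eta$ is ample.

\subsection{The Zariski closure of the Weyl group}

Let $R\subset Q\otimes\bc$ be the radical of the form, and let $E=(Q\otimes\bc)/R$. The dimension of $E$ is the rank of $A$. The induced form is non-degenerate, and it is indefinite on the real points, so $\dim E\geq2$. We use the same letter for a root and for its image in $E$.

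\begin{prop}\label{dense}
The image of $W$ is Zariski dense in $\mathrm{O}(E)$.
\end{prop}

\begin{proof}
A nonzero $W$-submodule of $E$ contains a vector $v$ with $s_iv\neq v$ for some $i$. So it contains $\alpha_i$, and then all the simple roots, since the Dynkin diagram is connected. Hence $E$ is irreducible. By Schur's lemma, its real points carry no definite invariant form, so the image of $W$ is infinite. Let $\kk\neq0$ be the Lie algebra of its Zariski closure. The socle of the $\kk$-module $E$ is $W$-stable, so $E$ is a semisimple $\kk$-module. Since $W$ contains reflections, it is enough to prove that $\kk=\mathfrak{so}(E)$.

Identify $\mathfrak{so}(E)$ with $\bigwedge^2E$ by $(u\wedge v)(y)=(u,y)v-(v,y)u$. Let $\alpha$ be a simple root. Any $\omega\in\kk$ can be written as $\omega_0+\alpha\wedge v$, with $v=\omega(\alpha)/(\alpha,\alpha)$ and $\omega_0(\alpha)=0$. The reflection in $\alpha$ acts on the two terms by $1$ and $-1$, so both lie in $\kk$. It follows that
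$$
M_\alpha:=\{v\in E\mid\alpha\wedge v\in\kk\}=\bc\alpha\oplus\kk\alpha .
$$
This subspace is $\kk$-stable, because $[\omega_0,\alpha\wedge u]=\alpha\wedge\omega_0(u)$ and the image of $\alpha\wedge v$ lies in $M_\alpha$.

The form is non-degenerate on $M_\alpha$. Indeed, let $N$ be its radical, let $M'$ be a $\kk$-stable complement of $N$ in $M_\alpha$, and choose $y\in M'$ with $(\alpha,y)\neq0$. For $v\in N$, the vector $(\alpha\wedge v)(y)=(\alpha,y)v$ lies in $M'\cap N$, so $v=0$.

Now suppose that $0\neq v\in\kk\alpha$, and let $\alpha'$ be a simple root adjacent to $\alpha$. Then $u=(\alpha\wedge v)(\alpha')$ is a nonzero element of $M_\alpha\cap\kk\alpha'$. In particular $\alpha'\wedge u\in\kk$. Choose $y\in M_\alpha$ with $(u,y)\neq0$. Since
$$
(\alpha'\wedge u)(y)=(\alpha',y)u-(u,y)\alpha'
$$
lies in $M_\alpha$, so does $\alpha'$. We have shown that $\kk\alpha'\neq0$ and $M_{\alpha'}\subset M_\alpha$.

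Some simple root satisfies $\kk\alpha\neq0$, and the diagram is connected. So $M_\alpha=E$ for every simple root $\alpha$, which means that $\kk=\bigwedge^2E$.
\end{proof}

Let $\bs=\sym(Q\otimes\bc)$ and $\sbar=\sym(E)$, and denote the projection by $f\mapsto\bar f$. Let $q\in\sbar^2$ be the invariant element dual to the form. The Laplacian $\Delta$ is defined on $\bs$ and on $\sbar$ by $\Delta(\lambda^k)=k(k-1)(\lambda,\lambda)\lambda^{k-2}$. It commutes with $W$. The theory of spherical harmonics gives
\begin{equation}\label{harm}
\sbar^k=(\sbar^k\cap\ker\Delta)\oplus q\sbar^{k-2},
\end{equation}
and says that the first summand is irreducible under $\mathrm{O}(E)$. So we obtain:

\begin{cor}\label{irreducible}
The $W$-module $\sbar^k/q\sbar^{k-2}$ is irreducible for every $k\geq0$.
\end{cor}

\subsection{Degrees on a Springer fiber}

We use Chow groups with complex coefficients, and their equivariant version \cite{eg}. The map $\lambda\mapsto c_1(\cl_\lambda)$ extends to a homomorphism $f\mapsto c(f)$ from $\bs$ to the operators on Chow groups. For a cycle $Z$ of dimension $k$ on $\xx$ and $f\in\bs^k$, let $\int_Zf$ be the degree of $c(f)\cap Z$. Let $\partial_if=(f-s_if)/\alpha_i$. The following formula is classical.

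\begin{lem}\label{demazure}
Let $Y$ be a variety, let $\pr:\xx\times Y\to Y$ be the projection, and let $D$ be a cycle on $X_w\times Y$. For $f\in\bs$, we have
$$
\pr_*\big(c(f)\cap\pi_i^*\pi_{i*}D\big)=-\pr_*\big(c(\partial_if)\cap D\big).
$$
The same holds equivariantly if $T$ acts on $Y$ and $D$ is $T$-stable.
\end{lem}

\begin{proof}
Write $f=f_0+\alpha_if_1$, with $f_0$ and $f_1$ invariant under $s_i$. Then $\partial_if=2f_1$, and $c(f_0)$ and $c(f_1)$ come from $G/P_i$. For a class $\xi$ on $G/P_i\times Y$, we have $\pi_{i*}\pi_i^*\xi=0$ and $\pi_{i*}(c(\alpha_i)\cap\pi_i^*\xi)=-2\xi$. The projection formula concludes the proof.
\end{proof}

If $ws_i>w$, then $[X_{ws_i}]=\pi_i^*\pi_{i*}[X_w]$. So for a reduced word $w=s_{i_1}\cdots s_{i_k}$, the lemma gives
$$
\int_{X_w}f=(-1)^k\,\partial_{i_1}\cdots\partial_{i_k}f .
$$
The operators $\partial_i$ commute with multiplication by $W$-invariant elements, such as the vectors of $R$ and, on $\sbar$, the element $q$. The Schubert classes generate the Chow groups of $\xx^{\leq n}$. Hence for every $k$-cycle $Z$, the linear form $\int_Z$ factors through $\sbar^k/q\sbar^{k-2}$.

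\begin{prop}\label{kernel}
Suppose that $\dim\xx_x\geq k$, and let $f\in\bs^k$. If $q$ does not divide $\bar f$, there is a closed irreducible subvariety $Z\subset\xx_x$ of dimension $k$ with $\int_Zf\neq0$.
\end{prop}

\begin{proof}
Let $K\subset\sbar^k/q\sbar^{k-2}$ be the common kernel of the forms $\int_Z$, for all such $Z$. It is a proper subspace, because $\cl_\eta$ is ample. By corollary \ref{irreducible}, it suffices to show that $K$ is $W$-stable.

Fix $Z$ and $i$. The class $c(\alpha_i)\cap[Z]$ is represented by a cycle $D$ supported on the zeros of $\sigma_i$ in $Z$. We take the divisor of $\sigma_i$ if this section is nonzero on $Z$, and any representative otherwise. By \S\ref{truncation}, the cycle $\pi_i^*\pi_{i*}D$ is supported on $\xx_x$. For $g\in\bs^k$ with image in $K$, lemma \ref{demazure} gives
$$
\int_Zs_ig=\int_Zg-\int_D\partial_ig=\int_Zg+\int_{\pi_i^*\pi_{i*}D}g=0 .
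$$
So the image of $s_ig$ lies in $K$.
\end{proof}

The dual statement is a form of the Springer correspondence.

\begin{cor}\label{span}
Suppose that $\dim\xx_x=k<\infty$. As $Z$ runs through the components of $\xx_x$, the functions $\lambda\mapsto\int_Z\lambda^k$ span the irreducible $W$-module of harmonic homogeneous polynomials of degree $k$ on $E$.
\end{cor}

\subsection{Joseph polynomials}

The $T$-equivariant Chow group of $\kn/\kg(M)$ is free of rank one over $\sym(\kt^*)$, with basis the fundamental class $[\kn]$. For an irreducible closed $B$-stable subset $V\subset\kn$ of codimension $k$, define $p_V$ by $[V]=p_V\cdot[\kn]$. It does not depend on $M$. Degenerating $V$ to a union of coordinate subspaces shows that $p_V$ is a nonempty sum of products of $k$ positive roots, see \cite{ms}, \S8.5. In particular $p_V\in\bs^k$.

The algebra homomorphism $\bs\to\bc$ given by $\lambda\mapsto-(\lambda,\eta)$ factors through $\sbar$. By (\ref{eta}), it is positive on the positive roots. Therefore
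\begin{equation}\label{nonzero}
\bar p_V\neq0 .
\end{equation}

\begin{prop}\label{joseph}
For every $w\in W$, we have $\Delta p_{V_w}=0$. Consequently $q$ does not divide $\bar p_{V_w}$.
\end{prop}

\begin{proof}
Define a degree preserving linear map $\Psi_w:\bs\to\sym(\kt^*)$ by the equality of $T$-equivariant classes
$$
\pr_*\big(c(f)\cap[S_w]\big)=\Psi_w(f)\cdot[\kn].
$$
We claim that $\Psi_w$ is the action on $\bs$ of an element of $\bq[W]$. We argue by induction on the length, starting from $\Psi_1=\mathrm{id}$.

Suppose that $ws_i>w$. Over the point $wB$, the section $\sigma_i$ is the coordinate of $x\in\kn_w$ along $\kg_{w\alpha_i}\subset\kn_w$. So its zero locus in $S_w^\circ$ is a subbundle $D^\circ$ of corank one. Let $D$ be the divisor of $\sigma_i$ on $S_w$. It is $T$-stable and represents $c(\alpha_i)\cap[S_w]$.

By \S\ref{truncation}, the effective cycle $\pi_i^*\pi_{i*}D$ is supported on the union of the $S_y$ with $y\leq ws_i$. By (\ref{dimS}), we can write
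$$
\pi_i^*\pi_{i*}D=\sum_{y\leq ws_i}m_y[S_y].
$$
The map $\pi_i$ is injective on $C_w$, and the generic point of $\pi_i^{-1}\pi_i(D^\circ)$ lies over $C_{ws_i}$. So $m_{ws_i}>0$. Lemma \ref{demazure} now gives
$$
\sum_{y\leq ws_i}m_y\Psi_y(f)=-\Psi_w(\alpha_i\partial_if)=\Psi_w(s_if)-\Psi_w(f).
$$
This expresses $\Psi_{ws_i}$ in terms of elements of smaller length, and proves the claim.

Put $k=d(w)$. The class $\pr_*(c(f)\cap[S_w])$ comes from $V_w$. It vanishes when $\deg f<k$, since its dimension then exceeds that of $V_w$. When $\deg f=k$, it equals $[V_w]$ times the degree of $c(f)$ on the generic fiber of $S_w\to V_w$. That fiber is projective of dimension $k$, and $\cl_\eta$ is ample on it. So $\Psi_w(\eta^k)=\kappa\,p_{V_w}$ with $\kappa>0$. By the claim, $\Psi_w$ commutes with $\Delta$, and we get
$$
\kappa\,\Delta p_{V_w}=\Psi_w\big(\Delta(\eta^k)\big)=0 .
$$
The last assertion follows from (\ref{harm}) and (\ref{nonzero}).
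\end{proof}

\begin{lem}\label{product}
The element $q$ does not divide any product of positive roots in $\sbar$.
\end{lem}

\begin{proof}
By (\ref{eta}), positive roots are nonzero in $E$. If $\dim E\geq3$, then $q$ is irreducible and we are done. If $\dim E=2$, the linear factors of $q$ are isotropic vectors. So it is enough to show that the form is anisotropic over $\bq$.

By (\ref{eta}), the simple roots lie in an open half-plane. If $r\geq3$, one of them is a non-negative combination of two others, which contradicts $(\alpha_i,\alpha_i)>0\geq(\alpha_i,\alpha_j)$. So $r=2$, and $n=a_{12}a_{21}\geq5$. The form is isotropic over $\bq$ only if $n(n-4)$ is a square. But $(n-3)^2<n(n-4)<(n-2)^2$.
\end{proof}

\section{Conjugacy and Steinberg cells}

\begin{prop}\label{conjugate}
Let $V\subset\kn$ be an irreducible closed $B$-stable subset of codimension $k$, such that $q$ does not divide $\bar p_V$. If $\dim\xx_x\geq k$, then $x\in\Ad(G)V$.
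\end{prop}

\begin{proof}
By proposition \ref{kernel}, there is a closed irreducible subvariety $Z\subset\xx_x$ of dimension $k$ with $\int_Zp_V\neq0$. Choose $m$ such that $V$ comes from $\kn/\kg(m)$. The sets ${}^bV/{}^b\kg(m)$, for $b\in Z$, form a closed subvariety $\mathcal V$ of the total space of $\ce_m|_Z$. Its class is $c(p_V)\cap[\ce_m|_Z]$, because the equivariant Chow groups of $B$ and $T$ agree.

The element $x$ defines a section $\sigma$ of $\ce_m|_Z$. The refined pull-back $\sigma^![\mathcal V]$ is a zero-cycle supported on $\sigma^{-1}(\mathcal V)$, and its degree is $\int_Zp_V\neq0$. So there is a point $b\in Z$ with $x\in{}^bV$.
\end{proof}

\begin{proof}[Proof of theorem \ref{main2}]
The polynomial $p_\ka$ is the product of the weights of $\kn/\ka$. So (1) follows from lemma \ref{product} and proposition \ref{conjugate}.

If $\xx_x$ is infinite dimensional, (1) shows that $x$ is conjugate into $\kg(m)$ for every $m\geq1$. This says that $0$ lies in the closure of $\Ad(G)x$. Conversely, by (\ref{sandwich}), the fiber of any element of $\kg(M)$ contains $\xx^{\leq n}$ once $M$ is large enough. So if $x$ is conjugate into every $\kg(M)$, then $\xx_x$ contains a translate of every $\xx^{\leq n}$. Since $W$ is infinite, $\xx_x$ is then infinite dimensional.
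\end{proof}

\begin{proof}[Proof of theorem \ref{main3}]
In (1), the inclusion of the left side in the right side is proposition \ref{semismall}(2). The other inclusion follows from propositions \ref{joseph} and \ref{conjugate}.

We turn to (2). The varieties $V_z$ and $V_{z^{-1}}$ have equal codimension by proposition \ref{semismall}(4). Conversely, let $V$ and $V'=V_{y^{-1}}$ be orbital varieties of codimension $k$. By (1), every $x\in V$ is conjugate into $V_y$. By proposition \ref{semismall}(2), the set of $b$ with $x\in{}^bV'$ then has dimension at least $k$. For $z\in W$, consider the closed subset
$$
Y_z=\{(b,x)\in S_z^\circ\mid x\in V\cap{}^bV'\}
$$
of $S_z^\circ$. The points of $V$ over which the fiber of $Y_z$ has dimension at least $k$ form a constructible set. As $z$ varies, these countably many sets cover $V$, so one of them is dense. For that $z$, we have
$$
\dim Y_z\geq\dim V+k=\dim S_z^\circ ,
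$$
and so $Y_z=S_z^\circ$. Projecting to $\kn$ gives $V_z=V$. Taking $b=zB$ gives $\kn_{z^{-1}}\subset V'$, hence $V_{z^{-1}}\subset V'$. This is an equality, since $d(z^{-1})=d(z)=k$.

It remains to prove (3). Suppose that $w$ and $w'$ are in the same cell. A very general $x\in\kn_w$ is conjugate into $\kn_{w'}$, so $d(w)=\dim\xx_x\geq d(w')$. By symmetry, $d(w)=d(w')$.

For the converse, we use two remarks. If $O$ is dense and open in $\kn_y$, the interior of $\Ad(B)O$ in $V_y$ is dense and $B$-stable. And a dense open $B$-stable subset of $V_y$ meets $\kn_y$. So if $V_y=V_{y'}$ and a general element of $\kn_y$ lies in a $G$-stable set $\Omega$, the same holds for $\kn_{y'}$. It also holds for $\kn_{y^{-1}}=\Ad(\dot y^{-1})\kn_y$.

Now suppose that $d(w)=d(w')$. By (2), choose $z$ with $V_z=V_w$ and $V_{z^{-1}}=V_{w'}$. Take $\Omega=\Ad(G)\kn_{w'}$, and pass from $w'$ to $z^{-1}$, then to $z$, then to $w$. We find that a general element of $\kn_w$ lies in $\Omega$. By symmetry, $w$ and $w'$ are in the same cell. The bound on the number of cells follows from theorem \ref{main1}(3).
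\end{proof}

\section{Absence of a fundamental domain}

Let $\tau=s_1\cdots s_r$ be a Coxeter element. Speyer \cite{speyer} proved that in an infinite irreducible Coxeter group, $\ell(\tau^k)=kr$ for all $k\geq0$. So the sets $\Phi_{\tau^k}$ increase with $k$.

\begin{lem}\label{escape}
For every positive root $\alpha$, real or imaginary, the absolute value of the height of $\tau^k\alpha$ tends to infinity with $k$.
\end{lem}

\begin{proof}
There are finitely many roots of each height, so it suffices to exclude $\tau^N\alpha=\alpha$ with $N>0$. Assume this equality. If $\tau^{-j}\alpha<0$ for some $j>0$, then $\alpha\in\Phi_{\tau^j}\subset\Phi_{\tau^{jN}}$, which is absurd. So $\mu=\sum_{j=1}^N\tau^{-j}\alpha$ is a sum of positive roots, and $(\mu,\eta)<0$.

On the other hand, $\tau\mu=\mu$. Each $s_i$ occurs once in $\tau$ and changes only the coefficient of $\alpha_i$. So every $s_i$ fixes $\mu$, and $(\mu,\eta)=0$. This is a contradiction.
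\end{proof}

\begin{prop}\label{diameter}
There exists $x\in\kn$ such that $\xx_x$ is finite dimensional and, for every $n$, some point of $\xx_x$ lies on no component of diameter at most $n$.
\end{prop}

\begin{proof}
Let $\delta=\max_wd(w)$, which is finite by theorem \ref{main1}. By (\ref{sandwich}), we can choose a positive multiple $m$ of $4$ such that $\dim\xx_x>\delta$ for all $x\in\kg(m)$. Put
$$
\ka_k=\kg(m)\cap\kn_{\tau^k},\qquad Y_k=\overline{\Ad(B)\ka_k}\subset\kg(m).
$$
The $Y_k$ form a decreasing sequence of irreducible closed subsets. By (\ref{tangent}) and lemma \ref{congruence}, their codimension in $\kn$ is at most $m^r+\dim\kn/\kg(m)$. So they are all equal to one set $Y$ for large $k$.

Fix $n$, and write $\Sigma=\Sigma_{n,\delta+1}$. Choose $M$ such that $\Sigma+\kg(M)=\Sigma$. By proposition \ref{semismall}(3), the set $\Sigma$ contains no $\kn_w$. By lemma \ref{escape}, for large $k$, every positive root $\alpha$ of height less than $M$ is sent by $\tau^k$ either to a negative root or to a root of height at least $m$. This gives
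$$
\kn_{\tau^{-k}}\subset\Ad(\dot\tau^{-k})\ka_k+\kg(M).
$$
So $\Ad(\dot\tau^{-k})\ka_k$ is not contained in $\Sigma$. Fix such a $k$ with $Y_k=Y$. The elements $x'\in\ka_k$ with $\Ad(\dot\tau^{-k})x'\notin\Sigma$ form a dense open subset of $\ka_k$. Their $B$-conjugates therefore include a dense open subset $O_n$ of $Y$. By the definition of $\Sigma$, for each $x\in O_n$ there is a point $b\in\xx_x$ such that the ball of radius $n$ around $b$ meets $\xx_x$ in dimension at most $\delta$.

Let $x$ be a very general point of $Y$ lying in all the $O_n$. By proposition \ref{semismall}(1), we have $\delta<\dim\xx_x\leq\codim Y$. All the components of $\xx_x$ have dimension greater than $\delta$. So no component through $b$ is contained in the ball of radius $n$ around $b$.
\end{proof}

\begin{proof}[Proof of theorem \ref{main4}]
Let $x$ be as in proposition \ref{diameter}, and suppose that $\xx_x=\Gamma\cdot F$. By proposition \ref{equidim}, finitely many components cover $F$. Let $n$ bound their diameters. The group $\Gamma$ permutes the components and preserves distances. So every point of $\xx_x$ lies on a component of diameter at most $n$, a contradiction.
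\end{proof}

\section{Examples}

\begin{example}
Suppose that $a_{ij}\leq-2$ for all $i\neq j$. Let $\beta_1,\dots,\beta_l$ be the elements of $\Phi_w$, in the order given by the reduced word of $w\neq1$. Each difference $\beta_{k+1}-\beta_k$ is $W$-conjugate to some $\alpha_i+\alpha_j$, so it is a positive imaginary root. Moreover $\langle\beta_{k+1},\beta_k^\vee\rangle=-a_{ij}>0$. The construction in the proof of lemma \ref{congruence} applies to this single chain, and gives $d(w)\leq1$. Since $\kn_w$ lies in some $\ku_i$, we have $d(w)=1$. So there are exactly two Steinberg cells, $\{1\}$ and its complement.
\end{example}

\begin{example}\label{star}
Let the Dynkin diagram be the simply laced star with centre $0$ and set of leaves $J=\{1,\dots,n\}$, where $n\geq12$. Its subdiagrams of finite type are contained in $J$ or in a diagram of type $D_4$. So the largest length of an element of a finite standard parabolic subgroup is $n$.

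Let $w=w_Js_0w_J$ and $\theta=\alpha_0+\alpha_1+\dots+\alpha_n$. Then $\Phi_w$ consists of $\theta$ and of the roots $\alpha_i$ and $\theta-\alpha_i$, for $i\in J$. In particular $V_w\subset\ku_J$. The roots in which $\alpha_0$ has coefficient one give a quotient $(\bc^2)^{\otimes n}$ of $\ku_J$, which we identify with the sections of $\mathcal O(1,\dots,1)$ on $(\bp^1)^n$. The vanishing of the coordinates of weights $\theta$ and $\theta-\alpha_i$ says that a section vanishes to order at least two at a certain point. By Bertini's theorem, the sections which do so at some point form a proper closed subset, and it is $B$-stable. So $V_w\neq\ku_J$, and $d(w)\geq n+1$.
\end{example}

\begin{example}
Suppose that $\det A\neq0$. By corollary \ref{span}, a Springer fiber of dimension $2$ has at least $(r-1)(r+2)/2$ components. For $E_{10}$ this gives $54$. The same expression is the exact number of components of the two dimensional fibers studied by Spaltenstein \cite{spa} in types $E_7$ and $E_8$, and by Lusztig \cite{l2} in the corresponding affine types.
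\end{example}

\begin{thebibliography}{99}

\bibitem{bh} Y. Benoist, P. de la Harpe, \emph{Adh\'erence de Zariski des groupes de Coxeter}, Compositio Math. 140 (2004), 1357--1366.

\bibitem{b} R. Bezrukavnikov, \emph{The dimension of the fixed point set on affine flag manifolds}, Math. Res. Lett. 3 (1996), 185--189.

\bibitem{ch} X. Chen, H. Hu, \emph{The boundness of Lusztig's $a$-function for Coxeter groups of finite rank}, arXiv:2503.06432.

\bibitem{dj} A. Dranishnikov, T. Januszkiewicz, \emph{Every Coxeter group acts amenably on a compact space}, Topology Proc. 24 (1999), 135--141.

\bibitem{eg} D. Edidin, W. Graham, \emph{Equivariant intersection theory}, Invent. Math. 131 (1998), 595--634.

\bibitem{fkv} M. Finkelberg, D. Kazhdan, Y. Varshavsky, \emph{Lusztig conjectures on $S$-cells in affine Weyl groups}, arXiv:2006.00451.

\bibitem{hs} X. He, F. Schremmer, \emph{Cocenter of Hecke algebras of Kac--Moody groups}, arXiv:2609.12385.

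\bibitem{h} R. Hotta, \emph{On Joseph's construction of Weyl group representations}, T\^ohoku Math. J. 36 (1984), 49--74.

\bibitem{j} A. Joseph, \emph{On the variety of a highest weight module}, J. Algebra 88 (1984), 238--278.

\bibitem{kac} V. Kac, \emph{Infinite dimensional Lie algebras}, third edition, Cambridge University Press, 1990.

\bibitem{kl} D. Kazhdan, G. Lusztig, \emph{Fixed point varieties on affine flag manifolds}, Israel J. Math. 62 (1988), 129--168.

\bibitem{kumar} S. Kumar, \emph{Kac--Moody groups, their flag varieties and representation theory}, Progress in Mathematics 204, Birkh\"auser, 2002.

\bibitem{lhecke} G. Lusztig, \emph{Hecke algebras with unequal parameters}, CRM Monograph Series 18, Amer. Math. Soc., 2003.

\bibitem{l2} G. Lusztig, \emph{On two-dimensional affine Springer fibres}, arXiv:2611.18938.

\bibitem{ms} E. Miller, B. Sturmfels, \emph{Combinatorial commutative algebra}, Graduate Texts in Mathematics 227, Springer, 2005.

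\bibitem{r} W. Rossmann, \emph{Invariant eigendistributions on a semisimple Lie algebra and homology classes on the conormal variety, I, II}, J. Funct. Anal. 96 (1991), 130--193.

\bibitem{spa} N. Spaltenstein, \emph{Classes unipotentes et sous-groupes de Borel}, Lecture Notes in Mathematics 946, Springer, 1982.

\bibitem{speyer} D. Speyer, \emph{Powers of Coxeter elements in infinite groups are reduced}, Proc. Amer. Math. Soc. 137 (2009), 1295--1302.

\bibitem{st} R. Steinberg, \emph{On the desingularization of the unipotent variety}, Invent. Math. 36 (1976), 209--224.

\bibitem{y} Z. Yun, \emph{Perverse filtration on the cohomology of affine Springer fibers}, arXiv:2606.01507.

\end{thebibliography}

\end{document}
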